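\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\def\bZ{\mathbb{Z}}
\def\bQ{\mathbb{Q}}
\def\bF{\mathbb{F}}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cU{\mathcal{U}}
\def\fm{\mathfrak{m}}
\def\perf{\mathrm{perf}}

\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{qtn}{Question}

\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\id}{id}

\title{Shafarevich morphisms and crystalline period maps in positive characteristic}
\author{Claude}
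\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the locus where a Tate class of an $F$-isocrystal extends integrally is a closed analytic subset, with no restriction on slopes or Hodge numbers. We apply this to the $\ell$-adic and crystalline realizations of a compatible system on a smooth projective variety over $\bar\bF_p$. If one closed Newton stratum has discrete monodromy, for instance if it is normal, then the Shafarevich morphism of the $\ell$-adic sheaf exists over a dense open subset, and it algebraizes the formal period map of the $F$-isocrystal.
\end{abstract}

\section{Introduction}

The Shafarevich morphism of a local system is a proper fibration that contracts exactly the subvarieties with finite monodromy. For semisimple complex local systems it was constructed by Eyssidieux \cite{Eys} on projective varieties, and by Brunebarbe \cite{Bru} and Deng--Yamanoi--Katzarkov \cite{DYK} on quasi-projective ones. Bakker--Brunebarbe--Tsimerman \cite{BBT} proved that it is algebraic and removed the semisimplicity assumption. The prototype is a variation of Hodge structure with discrete monodromy, where one takes the Stein factorization of Griffiths' period map \cite{Gri}.

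The problem makes sense over any field, but these constructions rest on period domains and harmonic maps. The method of Campana \cite{Cam} and Koll\'ar \cite{Kol93} is algebraic, but it only controls subvarieties through a very general point. Over $\bar\bF_p$ this leaves open the possibility that every point is exceptional.

\begin{qtn}
Does an arithmetic $\ell$-adic local system on a variety over $\bar\bF_p$ have a Shafarevich morphism? Is it given by a period map?
\end{qtn}

For abelian schemes one can use the moduli space and Oort's isogeny leaves \cite{Oort}. In higher weight there is no such moduli space, and no Grothendieck--Messing theory to provide local period coordinates. We work in the following setting, in arbitrary rank and weight.

\begin{definition*}
Let $X$ be a smooth connected projective variety over $\bar\bF_p$. A compatible pair $(\cL,\cE)$ on $X$ is the base change, from a model $X_0$ over a finite field, of a pure lisse $\bar\bQ_\ell$-sheaf $\cL_0$ and a convergent $F$-isocrystal $\cE_0$ whose characteristic polynomials of Frobenius at each closed point are equal and have rational coefficients.
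\end{definition*}

The $i$-th cohomology of a smooth projective family over $X$ is an example \cite{KM,Xu}. By the existence of companions \cite{Dri,KedII}, every irreducible lisse sheaf on $X_0$ with determinant of finite order is a direct summand of some $\cL_0$.

Let $X_{\geq\nu}$ be the closed subset where the Newton polygon of $\cE$ lies on or above a polygon $\nu$. A \emph{closed Newton stratum} is a connected component $Z$ of some $X_{\geq\nu}$ on which the polygon equals $\nu$. Closed Newton strata always exist. We will see that $\cE$ is \'etale locally constant on $Z$, so that it has a monodromy group $\Gamma_Z$ in the $p$-adic Lie group $\Aut(\cE_z)$, $z\in Z$. This group is finite when $Z$ is normal, or just geometrically unibranch.

\begin{thmintro}\label{main}
Let $(\cL,\cE)$ be a compatible pair on a smooth connected projective variety $X$ over $k=\bar\bF_p$. Assume that $\Gamma_Z$ is discrete for one closed Newton stratum $Z$. Then there are a dense open subset $X^\circ\subset X$ and a proper surjective morphism with connected fibres $\sh\colon X^\circ\to Y$ with the following properties.
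\begin{enumerate}
\item Let $f\colon T\to X$ be a morphism from a connected projective variety whose image meets $X^\circ$. Then $f^*\cL$ has finite monodromy if and only if $f(T)$ lies in a fibre of $\sh$.
\item Let $\Spec k[[u]]\to X$ be an arc whose generic point lies in $X^\circ$. Then $\cE$ is constant along the arc if and only if the arc lies in a fibre of $\sh$.
\end{enumerate}
\end{thmintro}

The second assertion says that the formal leaves along which $\cE$ is constant are algebraic. Passing to an open subset is necessary, in contrast with the complex case: see Section \ref{additional}.

The assumption on $\Gamma_Z$ corresponds to the discreteness of monodromy in Griffiths' theory. We expect it to hold for every compatible pair, but we have not been able to prove this when all closed Newton strata have non-unibranch points. We also do not treat non-proper $X$.

The main tool holds for all $F$-isocrystals, with no such assumption. It is the counterpart of the analyticity of Hodge loci. Let $k$ be an algebraically closed field of characteristic $p$, and let $C$ be a completed algebraic closure of $k((t))$.

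\begin{thmintro}[see Theorem \ref{tate}]\label{tate intro}
Let $\cH$ be a convergent $F$-isocrystal with an integral structure on a smooth $k$-variety, and let $v$ be a Tate class of $\cH$ on a closed subvariety $V$. In the tube of $V$ over $C$, the points at which $v$ extends to an integral Tate class form a closed rigid analytic subset.
\end{thmintro}

For homomorphisms of $p$-divisible groups and for line bundles on K3 surfaces, statements of this kind come from deformation theory \cite[Proposition 2.9]{RZ96}, \cite{DelK3}. Our proof starts from Dwork's Frobenius trick \cite{KatzDwork}, which leads to equations involving $p$-power roots of unbounded order. We then use the crystal property as a Lipschitz estimate to remove the roots. These two steps are in the spirit of Scholze's approximation lemma \cite{Sch} and of the Brian\c{c}on--Skoda theorem.

Theorem \ref{tate intro} yields an analogue of Reeb's stability theorem for foliations, from which we deduce Theorem \ref{main}.

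\begin{thmintro}\label{stability}
Let $\cE$ be a convergent $F$-isocrystal on a smooth connected projective $k$-variety $X$. Assume that $\cE$ is \'etale locally constant, with discrete monodromy, on one closed Newton stratum. If the non-constant arcs along which $\cE$ is constant are Zariski dense in $X$, then there is a dominant family of projective curves in $X$ on which the Newton polygon is constant.
\end{thmintro}

\section{$F$-isocrystals over perfect rings}

Until Section \ref{pairs}, $k$ is any algebraically closed field of characteristic $p$. Varieties are reduced but may be reducible. All $F$-isocrystals are convergent, and their Frobenius is denoted by $\Phi$. A \emph{Tate class} is a morphism from the unit $F$-isocrystal. We write $\cO$ and $\fm$ for the ring of integers of $C$ and its maximal ideal. The residue field is $k$.

\subsection{Digits}

Let $S$ be a perfect $k$-algebra. Every $x\in W(S)[1/p]$ has a unique expansion $x=\sum_{i\gg-\infty}p^i[x_i]$. We call the $x_i$ the \emph{digits} of $x$, and those with $i<0$ its \emph{polar digits}.

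\begin{lem}\label{digits}
Let $\varepsilon\in S$ and $x,x'\in W(S)[1/p]$.
\begin{enumerate}
\item The ring $W(S)/[\varepsilon]$ is $p$-torsion-free and $p$-adically complete. Moreover, $x\in W(S)+[\varepsilon]W(S)[1/p]$ if and only if the polar digits of $x$ lie in $\varepsilon S$.
\item Each polar digit of $x+x'$ is a sum of monomials in the polar digits of $x$ and $x'$, with exponents in $\bZ[1/p]_{\geq0}$ and of total degree one.
\end{enumerate}
\end{lem}

\begin{proof}
Multiplication by $[\varepsilon]$ multiplies each digit by $\varepsilon$, and the polar digits of $x$ only depend on $x$ modulo $W(S)$. This gives 1. The $i$-th digit of a sum is a universal polynomial over $\bF_p$ in $p$-power roots of the digits of index at most $i$. It is homogeneous of degree one because multiplication by a Teichm\"uller element is additive.
\end{proof}

\subsection{Evaluation}

Let $\cH$ be an $F$-isocrystal on a smooth $k$-variety $Y$. Up to a Tate twist, it comes from a coherent $F$-crystal \cite[Th\'eor\`eme 2.4.2]{Ber}. For $b\in Y(S)$, evaluation on $W(S)$ gives a finite projective $W(S)[1/p]$-module $\cH_b$ with a Frobenius-linear bijection $\Phi$. We use two standard properties, both functorial in $S$.
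\begin{itemize}
\item[(E1)] The pair $(\cH_b/[\varepsilon],\Phi)$ only depends on $b$ modulo $\varepsilon$. Indeed, it is the value of $\cH$ on the divided power thickening $W(S)/[\varepsilon]\to S/\varepsilon$.
\item[(E2)] If $b$ modulo $\varepsilon$ factors through a closed subvariety $V$, then a Tate class of $\cH_{|V}$ defines a $\Phi$-invariant element of $\cH_b/[\varepsilon]$. Indeed, in a local lift of $Y$ the equations of $V$ become divisible by $p$ in $W(S)/[\varepsilon]$, so horizontal sections on the $p$-adic tube of $V$ can be evaluated there.
\end{itemize}

\begin{lem}[Dwork's trick]\label{dwork}
Let $y\in\cH_b$ be $\Phi$-invariant modulo $[\varepsilon]$. Then $\Phi^{j+1}y-\Phi^jy\in[\varepsilon^{p^j}]\cH_b$. For each $m\geq1$, the class of $\Phi^jy$ for large $j$ is the unique $\Phi$-invariant element of $\cH_b/[\varepsilon^m]$ congruent to $y$ modulo $[\varepsilon]$.
\end{lem}

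\begin{proof}
The map $\Phi^j$ sends $[\varepsilon]\cH_b$ into $[\varepsilon^{p^j}]\cH_b$.
\end{proof}

\begin{defn}
An integral structure on $\cH$ is a coherent crystal $\cM$ with $\cM[1/p]=\cH^\vee$. An element of $\cH_b$ (resp.\ $\cH_b/[\varepsilon]$) is integral if its pairing with every section of $\cM$ lies in $W(S)$ (resp.\ $W(S)/[\varepsilon]$).
\end{defn}

We do not require $\cM$ to be locally free. Since $\cM$ is a crystal, the identifications in (E1) preserve integrality.

\begin{rem}\label{matrices}
Cover a smooth variety by finitely many affine charts $\Spec R$, and write the value of an $F$-isocrystal $\cE$ on $W(R^\perf)$ as a direct summand of a free $W(R^\perf)[1/p]$-module. Linear and semilinear maps between the modules $\cE_b$ are then given by matrices. Two finite generating sets of a $W(R^\perf)[1/p]$-module are expressed in terms of each other with bounded denominators. Hence, for any integral structure on $\Hom(p_1^*\cE,p_2^*\cE)$, integrality of a map and integrality of its matrix are equivalent up to a fixed power of $p$. This holds uniformly in the points, and also modulo $[\varepsilon]$.
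\end{rem}

\section{Tate loci}

\subsection{Definitions}

Let $\cH$ be an $F$-isocrystal with an integral structure on a smooth variety $Y$, and $v$ a Tate class of $\cH$ on a closed subvariety $V$. The \emph{tube} of $V$ is the rigid analytic space over $C$ whose points are the $b\in Y(\cO)$ with reduction $\bar b\in V(k)$. Such a point is congruent to $\bar b$ modulo some element of $\fm$. By (E2) and Lemma \ref{dwork}, $v$ defines compatible $\Phi$-invariant elements
\[v_{b,\varepsilon}\in\cH_b/[\varepsilon],\qquad \varepsilon\in\fm\setminus\{0\},\]
which only depend on the value of $v$ at $\bar b$.

\begin{defn}
Let $d_v(b)$ be the infimum of the $|\varepsilon|$ such that $v_{b,\varepsilon}$ is integral, with $d_v(b)=1$ if there is no such $\varepsilon$. The Tate locus of $v$ is the set $\{d_v=0\}$.
\end{defn}

\begin{lem}\label{lipschitz}
\begin{enumerate}
\item One has $d_v(b)=0$ if and only if the $v_{b,\varepsilon}$ are induced by an integral $\Phi$-invariant element of $\cH_b$.
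\item If $b'\equiv b$ modulo $\varepsilon\in\fm$, then $d_v(b')\leq\max(d_v(b),|\varepsilon|)$.
\end{enumerate}
\end{lem}

\begin{proof}
Local generators $m_1,\dots,m_s$ of $\cM$ embed $\cH_b$ as a direct summand of $W(\cO)[1/p]^s$. If $d_v(b)=0$, the vectors $(\langle m_i,v_{b,\varepsilon}\rangle)_i$ have a limit in $W(\cO)^s$, because $W(\cO)$ is $[t]$-adically complete. Its projection to $\cH_b$ induces all the $v_{b,\varepsilon}$. It is integral and $\Phi$-invariant because $W(\cO)[1/p]$ is $[t]$-adically separated. The converse is clear.

For 2, the identification (E1) sends $v_{b,\varepsilon}$ to $v_{b',\varepsilon}$ by the uniqueness in Lemma \ref{dwork}, and it preserves integrality.
\end{proof}

Theorem \ref{tate intro} is local. So assume that $Y$ is affine, with \'etale coordinates $x_1,\dots,x_n$. Fix $\varpi\in\fm\setminus\{0\}$ and consider the smooth affinoid space
\[T=\{b\in Y(\cO) : b \text{ modulo } \varpi \text{ factors through } V\}.\]
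These affinoids exhaust the tube as $|\varpi|\to1$. Let $A$ be the ring of analytic functions on $T$. Theorem \ref{tate intro} follows from a more precise statement.

\begin{thm}\label{tate}
There is a family of functions $h\in A$ whose common zero set is the Tate locus of $v$ in $T$, and such that $|h(b)|\leq d_v(b)$ whenever $d_v(b)<|\varpi|$.
\end{thm}

\subsection{Equations with fractional exponents}

Let $A^\circ\subset A$ be the subring of power-bounded elements, and let $S$ be the $\varpi$-adic completion of its perfection. The ring $S$ is perfect, and its elements define functions on $T$.

\begin{prop}\label{perfect equations}
Let $b_0\in T$ with $d_v(b_0)>0$. There is $g\in S$ such that $g(b_0)\neq0$ and $|g|\leq d_v^{\,n+1}$ on $T$.
\end{prop}

\begin{proof}
The tautological point $\beta\in Y(S)$ factors through $V$ modulo $\varpi$. Let $y_0\in\cH_\beta$ lift the element defined by $v$, and set $y_j=\Phi^jy_0$. Let $m_1,\dots,m_s$ generate $\cM$, and let $P_j\subset S$ be the finite set of polar digits of the $\langle m_i,y_j\rangle$. Write $|P_j(b)|=\max_{f\in P_j}|f(b)|$. Lemmas \ref{digits} and \ref{dwork} give, for $b\in T$,
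\begin{equation}\label{distance}
\max\big(d_v(b),|\varpi|^{p^j}\big)=\max\big(|P_j(b)|,|\varpi|^{p^j}\big).
\end{equation}

Let $I_j(c)\subset S$ be the ideal generated by the monomials in the elements of $P_j$, with exponents in $\bZ[1/p]_{\geq0}$, of total degree at least $c$. We claim that for $\eta\in\bZ[1/p]$ with $0<\eta<c$,
\begin{equation}\label{splitting}
I_j(c)\subset I_{j+1}(c-\eta)+\varpi^{\eta p^j}S.
\end{equation}
Indeed, $\langle m_i,y_j\rangle$ is the sum of $\langle m_i,y_{j+1}\rangle$ and of an element whose digits lie in $\varpi^{p^j}S$. By Lemma \ref{digits} and the additivity of $p$-th roots, a monomial of degree $c'\geq c$ in $P_j$ is a sum of monomials of degree $c'$ in $P_{j+1}$ and in elements of $\varpi^{p^j}S$. If the latter elements contribute at least $\eta$ to the degree, the monomial is divisible by $\varpi^{\eta p^j}$. Otherwise it lies in $I_{j+1}(c-\eta)$.

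Set $\eta_j=p^{-\lfloor j/2\rfloor-2}$. Then $\sum_{j\geq0}\eta_j\leq1$, and the sequence $\eta_jp^j$ is non-decreasing and unbounded. Choose $j$ with $|\varpi|^{\eta_jp^j}<d_v(b_0)^{n+2}$. By \eqref{distance}, some $f\in P_j$ satisfies $|f(b_0)|=d_v(b_0)$. Put $g_j=f^{n+2}$. Using \eqref{splitting} repeatedly, we find for $i\geq j$
\[g_i\in I_i(n+2-\eta_j-\dots-\eta_{i-1})\subset I_i(n+1),\qquad g_{i+1}-g_i\in\varpi^{\eta_ip^i}S.\]
Let $g=\lim g_i$. The choice of $j$ gives $|g(b_0)|=d_v(b_0)^{n+2}$. For every $b\in T$ and $i\geq j$,
\[|g(b)|\leq\max\big(|P_i(b)|^{n+1},|\varpi|^{\eta_ip^i}\big).\]
Letting $i\to\infty$ and using \eqref{distance}, we get $|g(b)|\leq d_v(b)^{n+1}$.
\end{proof}

\subsection{Removing the roots}

For $a\in T$ and $\rho=|\varepsilon|\in(0,|\varpi|]$, let $B(a,\rho)\subset T$ be the set of points congruent to $a$ modulo $\varepsilon$. The coordinates identify it with a closed polydisc of radius $\rho$. Let $\Omega=(\bZ[1/p]\cap[0,1))^n$.

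\begin{lem}\label{coefficients}
To each $g\in S$ one can attach functions $g_\alpha\in A$, $\alpha\in\Omega$, such that for all $a$ and $\rho$ as above,
\[|g(a)|\ \leq\ \sup_\alpha|g_\alpha(a)|\ \leq\ \rho^{-n}\sup_{B(a,\rho)}|g|.\]
\end{lem}

\begin{proof}
Assume first that $g\in A^{1/p^e}$. Since $T$ is \'etale over a polydisc and $C$ is perfect, $A^{1/p^e}$ is free over $A$ on the monomials $x^\alpha$ with $\alpha\in\Omega\cap p^{-e}\bZ^n$. Write $g=\sum x^\alpha g_\alpha$. The first inequality is clear.

On $B(a,\rho)$, write $x=x(a)+\varepsilon w$ with $w$ in the unit polydisc. Expanding $x_i^{j/p^e}=\big(x_i(a)^{1/p^e}+(\varepsilon w_i)^{1/p^e}\big)^j$, we get
\[g=\sum_{\gamma\in\Omega}(\varepsilon w)^\gamma h_\gamma(w),\qquad h_\gamma\in C\langle w\rangle,\]
where $(h_\gamma)$ is obtained from $(g_\alpha)$ by a unipotent triangular matrix with entries in $\cO$. Different $\gamma$ contribute different monomials in $w$. As the supremum norm is the Gauss norm,
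\[\sup_{B(a,\rho)}|g|\ \geq\ \rho^n\max_\gamma|h_\gamma(0)|\ =\ \rho^n\max_\alpha|g_\alpha(a)|.\]

Taking $\rho=|\varpi|$ shows that the linear maps $g\mapsto g_\alpha$ are bounded for the supremum norm, uniformly in $\alpha$ and $e$. The reduced affinoid algebra $A$ is complete for this norm. So these maps extend to $S$, and both inequalities pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tate}]
Take all the functions $g_\alpha$, for $g\in S$ with $|g|\leq d_v^{\,n+1}$. If $d_v(a)>0$, one of them is non-zero at $a$, by Proposition \ref{perfect equations} and the first inequality of Lemma \ref{coefficients}.

Suppose that $d_v(a)<\rho\leq|\varpi|$ with $\rho\in|C^\times|$. Then $d_v\leq\rho$ on $B(a,\rho)$ by Lemma \ref{lipschitz}. The second inequality gives $|g_\alpha(a)|\leq\rho^{-n}\rho^{n+1}=\rho$. Letting $\rho$ decrease to $d_v(a)$ concludes the proof.
\end{proof}

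\section{Constancy and monodromy}

\subsection{Locally constant $F$-isocrystals}

On a connected variety, a morphism of $F$-isocrystals is determined by its value at one point \cite[Lemma 1.8]{Crew}. In particular, morphisms between constant $F$-isocrystals are constant.

Let $\cE$ be \'etale locally constant on a connected variety $Z$, and let $z\in Z(k)$. The isomorphisms from the constant object $\cE_z$ to $\cE$ form an \'etale torsor under the abstract group $\Aut(\cE_z)$. Its connected component through $(z,\id)$ is a torsor under a subgroup $\Gamma_Z$, which we call the \emph{monodromy group}. It is finite if $Z$ is geometrically unibranch. See \cite[Expos\'e X, \S\S5--7]{SGA3} for these facts on torsors under constant groups.

The group $\Aut(\cE_z)$ is the unit group of a finite-dimensional $\bQ_p$-algebra. So if $\Gamma_Z$ is discrete, it has only finitely many elements $\gamma$ with $\gamma$ and $\gamma^{-1}$ in a given bounded set.

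\begin{lem}\label{descent}
Let $Z'\to Z$ be proper and surjective. An $F$-isocrystal on $Z$ that becomes constant on each connected component of $Z'$ is \'etale locally constant.
\end{lem}

\begin{proof}
Let $z\in Z(k)$. After replacing $Z$ by an \'etale neighbourhood of $z$, Stein factorization splits $Z'$ into open and closed pieces with connected fibre over $z$. On each piece, choose the trivialization by $\cE_z$ that is the identity on this fibre. The two pull-backs of this trivialization to $Z'\times_ZZ'$ agree on an open and closed subset containing the fibre over $z$. By properness, they agree everywhere after shrinking $Z$. We conclude by descent of morphisms of convergent isocrystals along proper surjective maps \cite[Theorem 4.6]{Ogus}.
\end{proof}

\subsection{Constancy along arcs}

Let $\cE$ be an $F$-isocrystal on a smooth projective variety $X$. An \emph{arc} is a point of $X(k[[u]])\subset X(\cO)$, where $u\in\fm\setminus\{0\}$ is algebraic over $k((t))$. Its \emph{generic point} is the image of $\Spec C$. Arcs lift along proper surjective morphisms.

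\begin{defn}
We say that $\cE$ is constant along $b\in X(\cO)$ if there is a $\Phi$-equivariant isomorphism $\psi_b\colon\cE_{\bar b}\otimes W(\cO)\to\cE_b$ that agrees with the identification (E1) modulo $[\varepsilon]$ for some $\varepsilon\in\fm$.
\end{defn}

For an arc, this says that the formal horizontal sections have coefficients in $W(k)[[u]][1/p]$, which is the usual notion. It holds if $b$ factors through a subvariety on which $\cE$ is \'etale locally constant, since $\cO$ is strictly henselian.

We fix an integral structure on the following $F$-isocrystal on $X\times X$:
\[\cH=\Hom(p_1^*\cE,p_2^*\cE)\oplus\Hom(p_2^*\cE,p_1^*\cE).\]
An isomorphism $\psi\colon\cE_b\to\cE_{b'}$ has \emph{height at most $N$} if $p^N(\psi,\psi^{-1})$ is integral.

\begin{lem}\label{uniform}
There is an integer $N$ such that $\psi_{b'}\psi_b^{-1}$ has height at most $N$ whenever $\cE$ is constant along two points $b,b'\in X(\cO)$ with the same reduction.
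\end{lem}

\begin{proof}
We use the following theorem of Rapoport--Zink \cite[Proposition 2.18]{RZ96}, \cite{RZ99}. Given an $F$-isocrystal $D$ over $k$ and $c\geq0$, there is $c'$ such that for each $W(C)$-lattice $M\subset D\otimes W(C)$ with $p^cM\subset\Phi M\subset p^{-c}M$, some $W(k)$-lattice $M'\subset D$ satisfies $p^{c'}M\subset M'\otimes W(C)\subset p^{-c'}M$.

Work in a chart as in Remark \ref{matrices}. The standard lattice cuts out a lattice in $\cE_b\otimes W(C)$. It satisfies the hypothesis with $c$ independent of $b$. Transport it by $\psi_b^{-1}$ and apply the theorem to $D=\cE_{\bar b}$. Only finitely many isomorphism classes of $D$ occur. We get a basis of $\cE_{\bar b}$ for which the matrices of $\psi_b^{\pm1}$ have entries in
\[p^{-c''}W(C)\cap W(\cO)[1/p]=p^{-c''}W(\cO),\]
with $c''$ independent of $b$.

Under $W(\cO)\to W(k)$, the map $\psi_b$ becomes the identity. So the transition matrices between this basis and the standard coordinates on $\cE_{\bar b}$ have entries in $p^{-c''}W(k)$. Hence $\psi_b^{\pm1}$ have entries in $p^{-2c''}W(\cO)$ in standard coordinates, and the lemma follows from Remark \ref{matrices}.
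\end{proof}

\section{Proof of Theorem \ref{stability}}

Let $Z\subset X_{\geq\nu}$ be the closed Newton stratum in the statement, let $z\in Z(k)$, and let $\tilde Z\to Z$ be the $\Gamma_Z$-torsor defined above. Fix $N$ as in Lemma \ref{uniform}.

Choose \'etale coordinates centred at $z$, and give them algebraically independent values in $t\,k[[t]]$. This defines an arc $a$ with reduction $z$, whose generic point is the generic point of $X$.

We define the \emph{leaf} $\Lambda\subset X(\cO)=X(C)$ through $a$. It consists of the points $b$ with $\bar b\in Z$ such that, for some $\varphi\colon\cE_z\to\cE_{\bar b}$ in the fibre of $\tilde Z$ over $\bar b$, the point $(a,b)$ lies in the Tate locus of $p^N(\varphi,\varphi^{-1})$.

For $b\in\Lambda$, Lemma \ref{lipschitz} gives $\Phi$-equivariant maps $\cE_a\to\cE_b$ and $\cE_b\to\cE_a$. They are inverse to each other by the uniqueness in Lemma \ref{dwork}. Thus
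\begin{equation}\label{isogeny}
\cE_a\simeq\cE_b\ \text{ by an isomorphism of height at most } N.
\end{equation}

\subsection{The leaf is algebraic}

For $\varpi\in\fm\setminus\{0\}$, let $T_\varpi\subset X_C^{\mathrm{an}}$ be the quasi-compact open subspace of points that factor through $Z$ modulo $\varpi$.

\begin{lem}\label{bounded}
The leaf $\Lambda$ is contained in $T_{\varpi_0}$ for some $\varpi_0$.
\end{lem}

\begin{proof}
Let $\nu(i)$ be the sum of the $i$ smallest slopes of $\nu$. Choose $s\geq1$ with $s\nu(i)\in\bZ$ for all $i$, and set $\Psi_i=p^{-s\nu(i)}\Phi^s$ on $\bigwedge^i\cE$. By the Dieudonn\'e--Manin classification, a point of $X(k)$ lies in $X_{\geq\nu}$ if and only if the powers of all the $\Psi_i$ are bounded at this point. In particular they are bounded at $z$.

For $b\in\Lambda$, (E1) and \eqref{isogeny} identify $\cE_b/[t]$ with $\cE_z\otimes W(\cO)/[t]$, with denominators bounded independently of $b$. So, in each chart $\Spec R$ of Remark \ref{matrices}, there is $c$ such that the matrices of $p^c\Psi_i^m$ are integral modulo $[t]$ at every $b\in\Lambda$ in the chart, for all $i$ and $m$.

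By Lemma \ref{digits}, the polar digits $f\in R^\perf$ of the entries of these matrices satisfy $|f(b)|\leq|t|$. Their common zero set is contained in $X_{\geq\nu}$. By the Nullstellensatz, there is $\delta>0$ such that the equations of $X_{\geq\nu}$ are bounded by $|t|^\delta$ on $\Lambda$. This proves the lemma, because $\bar b\in Z$ and $Z$ is open and closed in $X_{\geq\nu}$.
\end{proof}

\begin{prop}\label{algebraic}
The leaf $\Lambda$ is a Zariski closed subset of $X_C$.
\end{prop}

\begin{proof}
Fix $\varpi\in\fm$ with $|\varpi|>\max(|\varpi_0|,|t|)$. Choose finitely many affine \'etale $X$-schemes $X_i$, with \'etale coordinates, such that the $V_i=X_i\times_XZ$ cover $Z$ and $\tilde Z$ has a section $\varphi_i$ over $V_i$. Let $T_i\subset X_i(\cO)$ be the affinoid of points that factor through $V_i$ modulo $\varpi$. For $\gamma\in\Gamma_Z$, consider the Tate class
\[v_{i,\gamma}=p^N\big(\varphi_i\gamma,(\varphi_i\gamma)^{-1}\big)\quad\text{on }\{z\}\times V_i\subset X\times X_i.\]
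The preimage of $\Lambda$ in $T_i$ is the union over $\gamma$ of the sets
\[\Lambda_{i,\gamma}=\{b\in T_i : d_{v_{i,\gamma}}(a,b)=0\}.\]
Each of them is a closed analytic subset by Theorem \ref{tate}.

If $b\in\Lambda_{i,\gamma}$, then $\varphi_i\gamma$ has height at most $N$ at $\bar b$. The matrices of $\varphi_i^{\pm1}$ are bounded on $V_i(k)$, as one sees by evaluating on the perfection of $V_i$. So $\gamma$ and $\gamma^{-1}$ lie in a fixed bounded set. Since $\Gamma_Z$ is discrete, only finitely many $\Lambda_{i,\gamma}$ are non-empty.

The map $\coprod T_i\to T_\varpi$ is a quasi-compact \'etale covering. By faithfully flat descent \cite{BG}, applied to the reduced ideal sheaf, $\Lambda$ is a closed analytic subset of $T_\varpi$. Now $X_C^{\mathrm{an}}$ is admissibly covered by $T_\varpi$ and by the locus where some local equation of $Z$ has absolute value at least $|\varpi|$. The latter does not meet $\Lambda$, by Lemma \ref{bounded}. So $\Lambda$ is a closed analytic subset of $X_C^{\mathrm{an}}$, and we conclude by rigid GAGA.
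\end{proof}

\subsection{The leaf has positive dimension}

Let $w$ be the Tate class $p^N(\id,\id)$ on the diagonal of $X\times X$. For $m\geq2$, let $J_m$ be the scheme of jets $\Spec k[\tau]/(\tau^m)\to X$. In a chart with \'etale coordinates $x$, a jet $\xi$ is a point $b$ together with a polynomial $x(b)+c_1\tau+\dots+c_{m-1}\tau^{m-1}$. For $\xi\in J_m(\cO)$ and $\tau_0\in\fm$, substituting $\tau_0$ for $\tau$ gives a point $\xi(\tau_0)\in X(\cO)$.

\begin{lem}\label{jets}
There is a closed subset $G_m\subset J_m$, stable under rescaling $\tau$, such that a jet $\xi\in J_m(\cO)$ based at $b$ factors through $G_m$ if and only if
\begin{equation}\label{contact}
d_w\big(b,\xi(\tau_0)\big)\leq|\tau_0|^m\quad\text{for all sufficiently small }\tau_0\neq0.
\end{equation}
\end{lem}

\begin{proof}
Let $R$ be the perfection of the coordinate ring of a chart of $J_m$, and let $S$ be the $\tau$-adic completion of $R[\tau^{1/p^\infty}]$. The universal base point and the universal polynomial define a point of $(X\times X)(S)$, which lies on the diagonal modulo $\tau$. By Lemma \ref{dwork}, $w$ extends uniquely to a $\Phi$-invariant element modulo $[\tau^m]$.

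By Lemma \ref{digits}, the integrality of this element after specializing $R$ means that finitely many polar digits $f\in S$ specialize to multiples of $\tau^m$. Modulo $\tau^m$, each $f$ is a finite sum $\sum_{e<m}f_e\tau^e$ with $f_e\in R$. Let $G_m$ be the common zero set of the $f_e$. By (E1) and functoriality, it does not depend on the chart and is stable under rescaling.

Condition \eqref{contact} says that $|\sum_{e<m}f_e(\xi)\tau_0^e|\leq|\tau_0|^m$ for each $f$ and all small $\tau_0$. This holds exactly when all the $f_e(\xi)$ vanish.
\end{proof}

\begin{prop}\label{positive}
The leaf $\Lambda$ contains $a$ and has positive dimension at $a$.
\end{prop}

\begin{proof}
Let $b=b(u)$ be a non-constant arc along which $\cE$ is constant. If its coordinates are series in $u^p$, replace $u$ by $u^p$. After finitely many steps we have $db/du\neq0$.

For $|\tau_0|<|u|$, the point $b(u+\tau_0)$ is the image of $b$ under a continuous $k$-endomorphism of $C$. So $\cE$ is constant along it too, and $d_w(b,b(u+\tau_0))=0$ by Lemma \ref{uniform}. By Lemma \ref{lipschitz}, the jet $b(u+\tau)\bmod\tau^m$ satisfies \eqref{contact}. It therefore lies in $G_m$, and its coefficient $c_1$ is non-zero.

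Such arcs are Zariski dense by assumption. Hence $G_m\cap\{c_1\neq0\}$ dominates $X$, and it has a $C$-point $\xi$ based at $a$. After rescaling $\tau$, we may assume that $\xi\in G_m(\cO)$.

In the notation of the proof of Proposition \ref{algebraic}, choose a point of some $V_i$ over $z$, and $\gamma$ such that $\varphi_i\gamma$ is the identity at this point. For points $b$ reducing to it, $d_{v_{i,\gamma}}(a,b)=d_w(a,b)$. Let $I$ be the ideal of the analytic local ring of $X_C$ at $a$ generated by the functions $h(a,\cdot)$, where $h$ runs over the family of Theorem \ref{tate} for $v_{i,\gamma}$. Its zero set lies in $\Lambda$.

By \eqref{contact}, $|h(a,\xi(\tau_0))|\leq|\tau_0|^m$ for small $\tau_0$. So $\xi$ annihilates $I$. As $c_1\neq0$, the quotient of the local ring by $I$ surjects onto $C[\tau]/(\tau^m)$. The ideal $I$ does not depend on $m$, so this quotient is not Artinian.
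\end{proof}

By Propositions \ref{algebraic} and \ref{positive}, $\Lambda$ contains an integral projective curve through $a$. By \eqref{isogeny}, the Newton polygon at each point of this curve is the generic Newton polygon of $X$. The curve is thus contained in $U_C$, where $U\subset X$ is the open Newton stratum. Spread it out to a family of projective curves in $U$ over a $k$-variety. This family dominates $X$, because $a$ maps to the generic point. This proves Theorem \ref{stability}. \qed

\section{Compatible pairs}\label{pairs}

From now on $k=\bar\bF_p$, and $(\cL,\cE)$ is a compatible pair on $X$. We enlarge the finite field of definition whenever needed.

\begin{lem}\label{chebotarev}
Two pure $F$-isocrystals on a smooth projective variety over a finite field, with the same Frobenius polynomials, become isomorphic over $k$.
\end{lem}

\begin{proof}
They have isomorphic semisimplifications \cite[Theorem 3.3.1]{KedI}. A pure $F$-isocrystal is semisimple as an isocrystal \cite[Theorem 4.3.1]{AC}. So the obstruction to splitting off a subobject compatibly with $\Phi$ lies in the cokernel of $1-\Phi$ on a finite-dimensional space of horizontal maps. This cokernel vanishes over $k$, by Dieudonn\'e--Manin.
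\end{proof}

The next statement follows from Koshikawa's isotriviality theorem \cite{Kos}. See also Tsuzuki \cite{Tsu}.

\begin{prop}\label{isotrivial}
Let $T$ be an integral projective variety with a morphism to $X$. The following are equivalent:
\begin{enumerate}
\item the Newton polygon of $\cE$ is constant on $T$;
\item $\cL$ has finite monodromy on the normalization of $T$;
\item $\cE$ is constant on some smooth projective alteration of $T$.
\end{enumerate}
\end{prop}

\begin{proof}
By de Jong's theorem \cite{dJ} we may assume that $T$ is smooth. Clearly 3 implies 1. If 2 holds, then $\cL_0$ is constant on a finite \'etale cover of $T$. There $\cE_0$ has the Frobenius polynomials of a constant $F$-isocrystal, and Lemma \ref{chebotarev} gives 3.

Assume 1. To prove 2 we may take $T$ to be a curve, by the Lefschetz theorem. Then $\cE_0$ has a slope filtration on $T$ \cite{Katz}, \cite[Corollary 4.2]{KedNotes}. Since $T$ is projective, convergent and overconvergent objects coincide. So the irreducible constituents of $\cE_0\otimes\bar\bQ_p$ are isoclinic.

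Fix an embedding $\bar\bQ\to\bar\bQ_p$. Each irreducible constituent $\cL'$ of $\cL_0$ on $T$ has an irreducible crystalline companion \cite{Abe}. The Frobenius polynomials of $\cL_0$ are rational, so the sum of these companions is the semisimplification of $\cE_0\otimes\bar\bQ_p$, whichever embedding we fixed. Hence, at each closed point, the Frobenius eigenvalues of $\cL'$ all have the same valuation at any given place above $p$.

Twist $\cL'$ by a constant so that its determinant has finite order. Its eigenvalues are then units at all places above $p$, and such a sheaf has finite monodromy \cite[Remark 4.1]{Kos}. As $\cL$ is geometrically semisimple on $T$ \cite[Th\'eor\`eme 3.4.1]{WeilII}, 2 follows.
\end{proof}

\begin{cor}\label{constant polygon}
Let $T\to X$ be a morphism from a connected projective variety on which the Newton polygon is constant. Then $\cE$ is \'etale locally constant on $T$. Moreover, the Frobenius eigenvalues at two points of $T$, computed over the same finite field, agree up to roots of unity.
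\end{cor}

\begin{proof}
Apply Proposition \ref{isotrivial} to each irreducible component. The first assertion then follows from Lemma \ref{descent}. The second holds on each component, since $\cL_0$ becomes constant on a finite cover of it, and hence on $T$ by connectedness.
\end{proof}

In particular, $\Gamma_Z$ is defined for every closed Newton stratum $Z$.

\begin{lem}\label{specialization}
Let $\cU\to B$ be a flat projective morphism to an integral variety, and let $\cU\to X$ be a morphism. If the general fibre is connected and has constant Newton polygon, then the same holds for every fibre.
\end{lem}

\begin{proof}
We may assume that $B$ is a smooth curve. All fibres are then connected by Zariski's connectedness theorem. It remains to see that the polygon is constant on each irreducible component of each fibre.

For this we may treat the components of $\cU$ separately and pass to finite covers of $\cU$ and $B$. So we may assume that $\cU$ is normal and integral, that $\pi\colon\cU\to B$ has a section $\sigma$ and normal connected general fibres, and that the monodromy group of $\cL$ on $\cU$ is torsion-free. By Proposition \ref{isotrivial}, $\cL$ is trivial on the general fibres. Hence $\cL\simeq\pi^*\sigma^*\cL$ over a dense open subset of $B$, and so on all of $\cU$ by normality. Thus $\cL$ is trivial on every fibre, and Proposition \ref{isotrivial} concludes.
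\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Construction of the fibration}

Let $e\geq0$ be the largest integer for which $X$ has a dominant family of $e$-dimensional integral projective subvarieties with constant Newton polygon. Take the closure of such a family in the Hilbert scheme. By Lemma \ref{specialization}, all its members are connected and have constant polygon.

We use the quotient theorem of Campana and Koll\'ar, valid in every characteristic \cite[Theorem IV.4.16]{Kol96}. It provides a dense open subset $X^\circ\subset X$ and a proper surjective morphism $\sh\colon X^\circ\to Y$ whose fibres are the equivalence classes for chains of members of the family. These fibres are connected, have constant polygon, and have dimension at least $e$. By maximality, the general one has dimension $e$.

We shrink $Y$, and $X^\circ$ accordingly, so that $\sh$ is flat. We can also assume that its fibres are geometrically unibranch. Indeed, the generic fibre is regular, so after a purely inseparable base change the normalization is a universal homeomorphism with normal general fibres. By Proposition \ref{isotrivial} and Corollary \ref{constant polygon}, on each fibre $\cL$ has finite monodromy and $\cE$ is \'etale locally constant. This gives the ``if'' parts of both assertions.

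Using the Hilbert scheme, extend $X^\circ\to Y$ to a flat family $\cU\subset\bar Y\times X$ over a projective compactification $\bar Y$ of $Y$. The map $\cU\to X$ is surjective. By Lemma \ref{specialization}, each fibre $\cU_y$ is connected and has a constant Newton polygon $\nu_y$.

\subsection{Transverse arcs}

Call an arc in $X$ \emph{transverse} if its generic point lies in $X^\circ$, if $\cE$ is constant along it, and if its image in $\bar Y$ is not constant.

\begin{prop}\label{key}
The images of the transverse arcs are not Zariski dense in $\bar Y$.
\end{prop}

\begin{proof}
Suppose that they are dense. Taking an alteration of a multisection of $\cU\to\bar Y$, we get a smooth connected projective variety $X'$ with a morphism $X'\to\cU$ such that $X'\to\bar Y$ is surjective and generically finite. Let $\cE'$ be the pull-back of $\cE$ to $X'$. Its polygon at a point over $y$ is $\nu_y$. We check the hypotheses of Theorem \ref{stability} for $(X',\cE')$.

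Some fibre $\cU_y$ meets $Z$. It is connected with constant polygon, so it is contained in $Z$. Hence the preimage of $Z$ in $X'$ is non-empty. Any connected component of it is a closed Newton stratum of $X'$. Its monodromy group is conjugate to a subgroup of $\Gamma_Z$, and is therefore discrete.

Next, consider the two maps $f_1,f_2\colon\cU\times_{\bar Y}X'\to X$. The two images of a point lie in the same $\cU_y$. By Corollary \ref{constant polygon}, the Frobenius eigenvalues of $f_1^*\cL_0$ and $f_2^*\cL_0$ agree up to roots of unity at each closed point. Choose a smooth projective variety $X''$ surjecting onto $\cU\times_{\bar Y}X'$, on which lattices in both sheaves are trivial modulo $\ell^2$. The only root of unity congruent to $1$ modulo $\ell^2$ is $1$. So the two sheaves have the same Frobenius polynomials on $X''$, and Lemma \ref{chebotarev} gives $f_1^*\cE\simeq f_2^*\cE$ on $X''$.

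A transverse arc lifts to $\cU$, and then to $X''$. By this isomorphism, its projection to $X'$ is a non-constant arc along which $\cE'$ is constant. These arcs have dense image in $\bar Y$, so they are dense in $X'$.

Theorem \ref{stability} now gives a dominant family of projective curves in $X'$ with constant polygon. Their images form a dominant family of curves $B\subset\bar Y$ on which $\nu_y$ is constant. The closures of the $\sh^{-1}(B\cap Y)$ in $X$ have constant polygon and dimension $e+1$, and they form a dominant family. This contradicts the maximality of $e$.
\end{proof}

Remove from $Y$ the closure of the images of the transverse arcs. Then any arc with generic point in $X^\circ$ along which $\cE$ is constant has constant image in $Y$. Since the fibres of $\sh$ are closed in $X$, the arc lies in a fibre. This proves assertion 2.

For assertion 1, suppose that $f^*\cL$ has finite monodromy. By Proposition \ref{isotrivial}, the polygon is constant on $f(T)$. Let $B\subset f(T)$ be an integral curve meeting $X^\circ$. By Corollary \ref{constant polygon}, $\cE$ is constant along a formal branch of $B$. So $B$ lies in a fibre by assertion 2, and in particular $B\subset X^\circ$. Any point of $f(T)$ is joined to a fixed point of $f(T)\cap X^\circ$ by a chain of curves in $f(T)$. By induction along the chain, $f(T)$ lies in a single fibre. \qed

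\section{Additional results}\label{additional}

A condition at a single point can force the curves with finite monodromy into a proper subvariety.

\begin{cor}
Let $(\cL,\cE)$ be a compatible pair on $X$. Assume that some point $z$, with Newton polygon $\nu$, is isolated in $X_{\geq\nu}$. Then a proper closed subset of $X$ contains every integral curve on whose normalization $\cL$ has finite monodromy, and every non-constant arc along which $\cE$ is constant.
\end{cor}

\begin{proof}
Theorem \ref{main} applies with $Z=\{z\}$. As in the proof of Proposition \ref{key}, one fibre of the flat family $\cU$ is contained in $Z$. So $e=0$, and we can take $X\setminus X^\circ$.
\end{proof}

Finally, the open subset in Theorem \ref{main} cannot be dispensed with.

\begin{prop}
There is a compatible pair on a smooth projective surface $X$ for which assertion 1 of Theorem \ref{main} cannot hold with $X^\circ=X$.
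\end{prop}

\begin{proof}
Take a totally indefinite quaternion division algebra over a real quadratic field, and a prime $p$ that is inert in the field and split in the algebra. Let $X$ be a connected component of the reduction modulo $p$ of the associated Shimura surface, at a small level prime to $p$. It is smooth and projective. Let $(\cL,\cE)$ be the first cohomology of the universal abelian scheme.

The non-ordinary locus $D$ is the zero set of the Hasse invariant, so it supports an ample divisor. Its components are projective lines \cite{TX}, on which $\cL$ is trivial. If assertion 1 held with $X^\circ=X$, the connected curve $D$ would lie in a fibre, and $\cL$ would have finite monodromy on $D$. By the Lefschetz theorem, $\cL$ would have finite monodromy on $X$. This contradicts Proposition \ref{isotrivial}, since the Newton polygon is not constant on $X$.
\end{proof}

In this example $D$ is a closed Newton stratum, and Rapoport--Zink uniformization \cite[Chapter 6]{RZ96} shows that $\Gamma_D$ is infinite and discrete.

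\end{document}
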